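\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Fb}{\overline{\mathbb F}}
\newcommand{\Eb}{\overline{E}}
\newcommand{\Pb}{\overline{P}}
\newcommand{\pp}{\mathfrak p}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\br}{\operatorname{br}}
\newcommand{\AH}{\operatorname{AH}}

\begin{document}

\title[Cyclotomic $p$-division fields]{Ordinary elliptic curves with $p$-division field in $\Q(\mu_{p^\infty})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a large prime. We prove that an elliptic curve defined over the infinite cyclotomic field $\Q(\mu_{p^\infty})$ cannot have all of its $p$-torsion rational over that field, unless it is potentially supersingular at $p$. More precisely, its $p$-primary torsion subgroup has order at most $p$. For all elliptic curves over $\Q(\mu_{p^\infty})$, supersingular or not, we bound this order by an absolute power of $p$. The proof combines a Kummer descent for Siegel units with a non-vanishing theorem for twisted $L$-values that is uniform in the level.
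\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime, and put $K_k=\Q(\mu_{p^k})$ and $K_\infty=\bigcup_k K_k$. We write $\pp$ for the unique prime above $p$ in any of these fields. This article concerns the $p$-primary torsion of elliptic curves $E$ \emph{defined over} $K_\infty$. A theorem of Ribet \cite{ribet1} says that $E(K_\infty)[p^\infty]$ is finite for each $E$, and we ask how large it can be as $E$ varies. The basic case is that of full $p$-torsion. The Weil pairing forces $\mu_p$ into any field over which $E[p]$ is rational, and one wants to know whether roots of unity of $p$-power order can be enough. For $p=2,3,5$ they are, since $X(p)$ is then a projective line. For instance, the curve $y^2+y=x^3-x^2-10x-20$ is ordinary at $5$, and its $5$-torsion is defined over $\Q(\mu_5)$.

Earlier work on larger primes deals with the bottom layer $K_1$, where the problem was taken up by Merel \cite{merel}. Together with results of Halberstadt, Merel and Stein \cite{merelstein}, and Rebolledo \cite{rebolledo}, his work shows that no curve over $K_1$ has full $p$-torsion when $5<p<1000$. With Kowalski and Michel, he also proved that for large $p$ such a curve would have potentially good reduction at $\pp$. Curves with good ordinary reduction were excluded by a computation for each $p$. Other results in this direction require the curve to come from a fixed number field; see \cite{allengenao}, \cite{cdkn}, \cite{kim}.

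Our main result treats all layers of the tower at once.

\begin{thm}\label{thm-main}
There is an effectively computable constant $p_0$ with the following property. Let $p\geq p_0$ be a prime, and let $E/K_\infty$ be an elliptic curve with potentially ordinary or potentially multiplicative reduction at $\pp$. Then $E[p]\not\subseteq E(K_\infty)$.
\end{thm}

A supersingular curve cannot have full $p$-torsion over $K_1$, for reasons of ramification. Thus the first layer of the theorem answers Merel's question for large primes.

\begin{cor}\label{cor-merel}
If $p\geq p_0$, then no elliptic curve $E/\Q(\mu_p)$ satisfies $E[p]\subseteq E(\Q(\mu_p))$.
\end{cor}

We also obtain a uniform version of the $p$-primary part of Ribet's theorem.

\begin{thm}\label{thm-primary}
Let $p\geq p_0$, and let $E/K_\infty$ be any elliptic curve.
\begin{enumerate}
\item If $E$ is not potentially supersingular at $\pp$, then $\#E(K_\infty)[p^\infty]\leq p$.
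\item In all cases, $\#E(K_\infty)[p^\infty]\leq p^{81}$.
\end{enumerate}
\end{thm}

We have not been able to exclude potentially supersingular curves with full $p$-torsion in the higher layers. We show only that their $j$-invariants lie in $K_{40}$. We have not computed $p_0$, nor tried to optimize the numbers $40$ and $81$.

The argument for ordinary curves is modelled on Kummer's criterion for the first case of Fermat's equation, and is a relative of Mazur's Eisenstein descent \cite{mazur1}. If $E[p]$ is rational, then a product of Siegel units whose exponents form a polynomial of low degree on $E[p]$ generates the $p$-th power of an ideal. By Herbrand's theorem, many of its eigencomponents are $p$-th powers. Locally at $\pp$, these components are controlled by values of Eisenstein series modulo $p$. A count of zeros on the reduction of $E$ shows that these values cannot all vanish. This local argument can absorb only a limited number of layers, so we first show that every $K_\infty$-point of $X_0(p)$ is defined over $K_{40}$.

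The article is organized as follows. Section \ref{sec-prior} states the results that we take from the literature. Section \ref{sec-prelim} contains lemmas on Bernoulli numbers, Siegel units, and sums of values of $\wp$. In Section \ref{sec-x0} we study $X_0(p)$ over $K_\infty$ and settle the multiplicative case. Theorem \ref{thm-main} is proved in Section \ref{sec-main}, and its consequences are deduced in Section \ref{sec-cons}.

\section{Prior literature}\label{sec-prior}

Throughout, $p$ is larger than a suitable absolute constant, and all implied constants are absolute and effective. We fix embeddings of $\Qb$ in $\mathbb C$ and in $\Qb_p$. Let $\Delta\cong\F_p^\times$ be the torsion subgroup of $\Gal(K_\infty/\Q)$, and let $\omega$ be the Teichm\"uller character. If $y$ lies in a $\Z_p[\Delta]$-module, then $y^{(i)}$ is its component in the $\omega^i$-eigenspace.

Let $W$ be the ring of Witt vectors of $\Fb_p$, and put $L_k=W[1/p](\mu_{p^k})$. We normalize the valuation by $v(p)=1$, so that $v(L_k^\times)=e_k^{-1}\Z$ with $e_k=(p-1)p^{k-1}$.

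\begin{defn}
A residue class modulo $p-1$ is \emph{regular} if it contains an odd $i$ with $3\leq i\leq p-2$ and $p\nmid B_{p-i}$.
\end{defn}

\begin{thm}[Herbrand, Iwasawa; see {\cite[Theorem 6.17, Proposition 13.22]{wash}}]\label{thm-herbrand}
If $i$ is regular, then the $\omega^i$-eigenspace of the $p$-part of the class group of $K_k$ is trivial for every $k\geq1$.
\end{thm}

Next we recall some facts about $J=J_0(p)$. By a newform we always mean a normalized newform $f=\sum a_nq^n$ of weight $2$ for $\Gamma_0(p)$. Its coefficients are real, and $a_p=\pm1$. For a primitive Dirichlet character $\chi$ we put $L(f,\chi,s)=\sum a_n\chi(n)n^{-s}$. Note that $L(f,\overline\chi,1)$ is the complex conjugate of $L(f,\chi,1)$.

\begin{thm}[Shimura, \cite{shimura}; Kato, {\cite[\S14]{kato}}]\label{thm-kato}
Let $f$ be a newform, and let $\chi$ be a character of $\Gal(K_k/\Q)$.
\begin{enumerate}
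\item If $L(f,\chi,1)=0$, then $L(f^\tau,\chi^\tau,1)=0$ for all $\tau\in\Gal(\Qb/\Q)$.
\item If $L(f,\chi,1)\neq0$, then the subspace of $J(K_k)\otimes\Qb$ on which the Hecke algebra acts through $f$ and the Galois group acts through $\chi$ is zero.
\end{enumerate}
\end{thm}

\begin{thm}[Deligne--Rapoport, Mazur; see {\cite[II.9.7]{mazur1}, \cite[\S3]{ribet2}}]\label{thm-mazur}
The variety $J$ has toric reduction at $p$. If $\mathcal X$ is the character group of the torus, then $J[p]$ is, over $\Q_p$, a Hecke-equivariant extension of $\mathcal X/p\mathcal X$ by $\operatorname{Hom}(\mathcal X,\mu_p)$, and Frobenius acts on $\mathcal X$ as $U_p$. The ideal of the Hecke algebra generated by $U_p-1$ and the $T_\ell-1-\ell$ has index equal to the numerator of $(p-1)/12$.
\end{thm}

We fix an integer $c$, prime to $6p$, which is a primitive root modulo $p$.

\begin{thm}[{\cite[Proposition 1.3]{kato}}]\label{thm-theta}
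Every elliptic curve $E$ over a scheme carries a canonical unit $\theta$ on $E\smallsetminus E[c]$ with divisor $c^2(0)-E[c]$, compatible with base change. On the Tate curve,
$$\theta(Z)=q^{(c^2-1)/12}(-Z)^{(c-c^2)/2}\frac{\gamma(Z)^{c^2}}{\gamma(Z^c)},\qquad \gamma(Z)=\prod_{n\geq0}(1-q^nZ)\prod_{n\geq1}(1-q^nZ^{-1}).$$
\end{thm}

Suppose that $6$ is invertible and that $D$ is a non-zero invariant derivation on $E$. Let $\wp$ be the coordinate with $(D\wp)^2=4\wp^3-g_2\wp-g_3$, and put $\wp^{(n)}=D^n\wp$. Over $\mathbb C$, the function $\theta$ is a constant multiple of $\sigma(z)^{c^2}/\sigma(cz)$. This gives the universal identity
\begin{equation}\label{eq-dlog}
D^r\log\theta=c^r\,\wp^{(r-2)}\circ[c]-c^2\,\wp^{(r-2)}\qquad(r\geq2).
\end{equation}

\begin{thm}[Serre--Tate; see \cite{katzST}]\label{thm-ST}
Let $\Eb/\Fb_p$ be ordinary, and fix a generator of its $p$-adic Tate module, with image $\Pb\in\Eb[p]$. The deformations of $\Eb$ are classified by a parameter $q\in\widehat{\mathbb G}_m$, namely the class of the $p$-divisible group as an extension of $\Q_p/\Z_p$ by $\mu_{p^\infty}$. The formal group of each deformation is identified with $\widehat{\mathbb G}_m$. The points of order $p$ lifting $\Pb$ correspond to the solutions of $u^p=q$. When $q=1$, the point corresponding to $u$ is the constant section $\Pb$ translated by $u^{\pm1}\in\widehat{\mathbb G}_m$, the sign being a matter of convention.
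\end{thm}

The last result is needed only for Theorem \ref{thm-primary}(2). For a curve with good supersingular reduction, let $h(E)\in(0,1]$ be the truncated valuation of its Hasse invariant.

\begin{thm}[Katz, Lubin; see {\cite[Theorem 3.3]{buzzard}}]\label{thm-lubin}
If $h(E)\geq p/(p+1)$, then $h(E/C)=1/(p+1)$ for every subgroup $C$ of order $p$. Otherwise, $h(E/C)=h(E)/p$ for all such subgroups but one.
\end{thm}

\section{Preliminary results}\label{sec-prelim}

We begin by showing that regular classes occur in every short interval. The proof uses the linear algebra behind Hermite's simultaneous approximations to exponentials.

\begin{lemma}\label{lem-bern}
Let $M=\lceil\sqrt p\,\rceil$. Among any $4M+3$ consecutive integers there is one whose class modulo $p-1$ is regular.
\end{lemma}
\begin{proof}
After we discard the classes $0,1,2$, there remain at least $2M$ consecutive classes represented in $[3,p-2]$. Since $B_n=0$ for odd $n\geq3$, it suffices to show that $p$ cannot divide $B_n$ for all $n$ in an interval $[N-M+1,N+M-1]\subseteq[2,p-3]$. Suppose that it does.

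Put $\phi=1/(e^z-1)=\sum B_nz^{n-1}/n!$, and let $\Lambda$ denote the coefficient of $z^{N-1}$. For $0\leq a,l<M$, the number $\Lambda(z^a\phi^{(l)})$ is a $p$-integral multiple of $B_{N-a+l}$, so it is divisible by $p$. From $(\phi^b)'=-b\phi^b-b\phi^{b+1}$ we see that $\phi,\dots,\phi^M$ are $\Z_{(p)}$-combinations of $\phi,\phi',\dots,\phi^{(M-1)}$. Moreover, $e^{bz}\phi^M=(\phi+1)^b\phi^{M-b}$. Hence
$$\Lambda(R\phi^M)\equiv0\bmod p$$
for every $R$ in the $\Z_{(p)}$-span of the functions $z^ae^{bz}$ with $0\leq a,b<M$.

The $n$-th derivative of $z^ae^{bz}$ at $0$ equals the $a$-th derivative of $x^n$ at $x=b$. Form the matrix of these numbers, with rows indexed by $0\leq n<N+M$. A linear relation modulo $p$ among the rows would give a non-zero polynomial over $\F_p$ of degree less than $N+M\leq M^2$ with $M$ distinct zeros of order at least $M$. So the rows are independent, and we can choose $R$ whose Taylor series agrees modulo $p$ with $z^{N+M-1}$ through degree $N+M-1$. The series $(z\phi)^M=1+\cdots$ is $p$-integral through that degree. Thus $\Lambda(R\phi^M)\equiv1\bmod p$, a contradiction.
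\end{proof}

The next proposition is the global half of the descent.

\begin{prop}\label{prop-global}
Let $E/K_k$ satisfy $E[p]\subseteq E(K_k)$. Let $m\colon E[p]\to\F_p$ be a polynomial function of degree at most $p-2$ with $m(0)=0$, and put
$$y_m=\prod_{R\in E[p]\smallsetminus\{0\}}\theta(R)^{m(R)}\ \in\ K_k^\times/K_k^{\times p}.$$
If $i$ is regular, then $y_m^{(i)}=1$.
\end{prop}
\begin{proof}
Let $\mathfrak l\neq\pp$ be a prime of $K_k$. If $E$ has potentially good reduction at $\mathfrak l$, then each $\theta(R)$ is a unit at $\mathfrak l$, because $R$ does not meet $E[c]$. Otherwise, $E$ becomes a Tate curve over a finite extension of the completion. Write $R=t^a\zeta^b$, where $t^p=q$ and $\zeta$ is a primitive $p$-th root of unity. Since $1-\zeta^b$ is a unit for $b\not\equiv0\bmod p$, the formula in Theorem \ref{thm-theta} shows that $\operatorname{ord}_{\mathfrak l}\theta(R)$ depends only on $a$. A polynomial of degree at most $p-2$ has sum zero over every affine line in $E[p]$. Hence $\operatorname{ord}_{\mathfrak l}y_m\equiv0\bmod p$.

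The same then holds for $y_m^{(i)}$. Also $\operatorname{ord}_\pp y_m^{(i)}\equiv0\bmod p$, because $\Delta$ fixes $\pp$ and $i\not\equiv0\bmod p-1$. So $y_m^{(i)}$ generates the $p$-th power of an ideal, whose class lies in the $\omega^i$-eigenspace of the $p$-torsion of the class group. By Theorem \ref{thm-herbrand}, the class $y_m^{(i)}$ is represented by a unit. Every unit of $K_k$ is a root of unity times a real unit. Since $i$ is odd and $i\not\equiv1\bmod p-1$, it follows that $y_m^{(i)}=1$.
\end{proof}

We now turn to characteristic $p$.

\begin{defn}\label{def-e}
Let $\Eb/\Fb_p$ be an ordinary elliptic curve with a point $\Pb$ of order $p$, and fix a non-zero invariant derivation $D$. For $2\leq r\leq p-1$ and $1\leq s\leq p-2$, put
$$e(r,s)=\sum_{a\in\F_p^\times}a^s\,\wp^{(r-2)}(a\Pb).$$
We say that $r$ is \emph{good} if $e(r,s)\neq0$ for some $s$ with $1\leq s\leq r-4$.
\end{defn}

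Rescaling $D$ by $\lambda$ multiplies $e(r,s)$ by $\lambda^r$, so goodness does not depend on $D$. The following symmetry is the reduction modulo $p$ of the functional equation of Katz's Eisenstein measure \cite{katzE}.

\begin{lemma}\label{lem-sym}
We have $e(r,s)=0$ if and only if $e(s+1,r-1)=0$.
\end{lemma}
\begin{proof}
By Cartier duality, $\Pb$ identifies the kernel of Frobenius with $\mu_p$, and so determines a derivation $D$. With this choice, $e(r,s)$ is a regular function on the moduli curve of pairs $(\Eb,\Pb)$. This is the ordinary part of the Igusa curve, which is irreducible \cite[Chapter 12]{km}. It therefore suffices to compare the two functions on the Tate curve over $\F_p((u))$ with $q=u^p$ and $\Pb=u$. We normalize the duality so that $D=Z\,d/dZ$ there. Up to a term independent of $Z$, we have $\wp(Z)=\sum_{n\in\Z}q^nZ/(1-q^nZ)^2$. Since $\sum_aa^s=0$, we obtain
$$e(r,s)=\bigl(1+(-1)^{r+s}\bigr)\sum_{d,d'\geq1}d^{\,r-1}d'^{\,s}u^{dd'}.$$
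This is unchanged when $(r,s)$ is replaced by $(s+1,r-1)$.
\end{proof}

\begin{prop}\label{prop-rows}
All integers $r$ with $5p/6\leq r\leq p-2$ are good, with at most one exception.
\end{prop}
\begin{proof}
For $a\in\F_p^\times$, let
$$\eta_a=\frac12\cdot\frac{D\wp-D\wp(a\Pb)}{\wp-\wp(a\Pb)}.$$
This function has simple poles at $-a\Pb$ and $0$, with residues $1$ and $-1$, and no others. By the addition formula, $D\eta_a(x)=\wp(x)-\wp(x+a\Pb)$. Put $H_r=\sum_aa^{r-1}\eta_a$. Since $\sum_aa^{r-1}=0$, the function $H_r$ is regular at $0$, and
$$D^sH_r(0)=-e(s+1,r-1)\qquad(1\leq s\leq p-2).$$

Suppose that $r$ is not good. By Lemma \ref{lem-sym}, $H_r-H_r(0)$ vanishes to order at least $r-3$ at $0$. Let $\psi=\prod_{a=1}^{(p-1)/2}(\wp-\wp(a\Pb))$, which has simple zeros at the non-zero multiples of $\Pb$ and a pole of order $p-1$ at $0$. Then $\Phi_r=(H_r-H_r(0))\psi$ has no pole except at $0$, where the order is at most $p+2-r\leq p/6+2$. Moreover,
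$$\Phi_r(-a\Pb)=a^{r-1}D\psi(-a\Pb)\neq0.$$

Now suppose that $r$ and $r'$ are two distinct exceptions. Then $R=\Phi_r/\Phi_{r'}$ has degree at most $p/6+2$, and $R(-a\Pb)=a^{r-r'}$. In particular, $R$ is not constant. The function $R\circ[2]-2^{r-r'}R$ vanishes at the $p-1$ non-zero multiples of $\Pb$, and its degree is at most $5(p/6+2)<p-1$. So it is zero. This gives $4\deg R=\deg R$, which is absurd.
\end{proof}

Finally, we need to compare Kummer classes that come from different layers. For $y\in L_k^\times$, let $\br(y)$ be the upper ramification break of $L_k(y^{1/p})/L_k$, with $\br(y)=0$ if $y$ is a $p$-th power. Then $\br(yy')\leq\max(\br(y),\br(y'))$, with equality when the two breaks differ.

\begin{lemma}\label{lem-break}
Let $1\leq j\leq k$, let $n\geq2$ be an integer, and let $y\in L_j$ satisfy $e_jv(y-1)\geq n$. Then $\br(y^{(i)})\leq\max(p^j-n,0)$ for all $i$. Equality holds if $e_jv(y-1)=n<p^j$, $p\nmid n$, and $n\equiv i\bmod p-1$.
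\end{lemma}
\begin{proof}
Let $U^n$ be the $n$-th group of principal units of $L_j$. The group $\Delta$ acts on $U^n/U^{n+1}$ through $\omega^n$. So $y^{(i)}\in U^n$, and $y^{(i)}\equiv y\bmod U^{n+1}$ if $n\equiv i\bmod p-1$. The residue field is algebraically closed and $pe_j/(p-1)=p^j$. Hence the elements of $U^{p^j}$ are $p$-th powers. For $n<p^j$, an element of $U^n$ defines a Kummer character of $L_j$ with break at most $p^j-n$, and the break is exactly $p^j-n$ if $p\nmid n$ and the element is not in $U^{n+1}$ \cite[Chapters I and III]{fv}. This proves the lemma for $k=j$.

For $k>j$, the smallest break of $L_k/L_j$ is $p^j-1$ \cite[Chapter IV]{serre}. Let $G$ and $H$ be the absolute Galois groups of $L_j$ and $L_k$. For $x<p^j-1$ we have $H^x=H\cap G^x$, and $G^{x+}$ surjects onto $G/H$. So $H^x/H^{x+}=G^x/G^{x+}$, and a character with break less than $p^j-1$ keeps its break on restriction to $H$.
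\end{proof}

\section{The curve $X_0(p)$ over the cyclotomic tower}\label{sec-x0}

Our first result follows Rohrlich's method of averaging over Galois conjugates \cite{rohrlich}; see \cite{central} for recent work on a fixed form and large $p$. Here the level is $p$ itself, and a mollifier disposes of the small solutions of $n^{p-1}\equiv1$.

\begin{prop}\label{prop-nonvan}
Let $f$ be a newform, and let $\chi$ be a primitive character modulo $Q=p^k$, where $k\geq40$. Then $L(f,\chi,1)\neq0$.
\end{prop}
\begin{proof}
Suppose that $L(f,\chi,1)=0$. Write $\chi=\chi_t\chi_w$, where $\chi_t$ has order dividing $p-1$ and $\chi_w$ has order $p^{k-1}$. The coefficient field of $f$ has degree less than $p$, so its compositum with $\Q(\mu_{p(p-1)})$ has degree prime to $p$. By Theorem \ref{thm-kato}(1), we get $L(f,\chi',1)=0$ for every $\chi'=\chi_t\chi_w^a$ with $a\equiv1\bmod p$. Let
$$\mathcal S=\{n : n^{p-1}\equiv1\bmod p^{k-1}\}.$$
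The average of $\chi'(n)$ over these characters is $\chi(n)$ if $n\in\mathcal S$, and $0$ otherwise. Let $\tau(\chi')$ be the Gauss sum, and let $h$ be prime to $p$. On opening the Gauss sums, the average of $\tau(\chi')^2\chi'(h)$ becomes a sum of $p(p-1)$ Kloosterman sums modulo $Q$, weighted by roots of unity. So it is at most $2p^2Q^{1/2}$ in absolute value.

The functional equation gives, for every $X>0$,
\begin{equation}\label{eq-afe}
0=\sum_n\frac{a_n\chi'(n)}{n}e^{-2\pi n/X}-\frac{\tau(\chi')^2}{Q}\sum_n\frac{a_n\overline{\chi'}(n)}{n}e^{-2\pi nX/Q^2}.
\end{equation}
Write $L(f,s)^{-1}=\sum b_mm^{-s}$, and put $c_n=\sum_{m\mid n,\ m\leq p^4}b_ma_{n/m}$. Then $c_1=1$, $c_n=0$ for $1<n\leq p^4$, and $a_n,b_n,c_n\ll n^{3/5}$. Apply \eqref{eq-afe} with $X=Q^{3/2}/m$, multiply by $b_m\chi'(m)/m$, sum over $m\leq p^4$, and average over $\chi'$. We obtain
$$\sum_{n\in\mathcal S}\frac{c_n\chi(n)}{n}e^{-2\pi n/Q^{3/2}}\ll p^2Q^{-1/2}\sum_{m\leq p^4}m^{-2/5}\bigl(mQ^{1/2}\bigr)^{3/5}\ll p^7Q^{-1/5}.$$
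The set $\mathcal S$ consists of $p-1$ classes modulo $p^{k-1}$. In each class, the least $n>p^4$ contributes $O(p^{-8/5})$ to the left side, and the larger ones contribute $O(Q^{9/10}/p^{k-1})$. The term $n=1$ is $1+O(Q^{-3/2})$. Therefore
$$1\ll p^{-3/5}+p^2Q^{-1/10}+p^7Q^{-1/5},$$
which is false for $k\geq40$ and $p$ large.
\end{proof}

\begin{thm}\label{thm-x0}
We have $X_0(p)(K_\infty)=X_0(p)(K_{40})$.
\end{thm}
\begin{proof}
Let $k>40$. We first check that $J(K_k)[p]=0$. If not, then $J[p]\otimes\Fb_p$ contains a Hecke eigenline on which Galois acts through a power $\omega^i$. Restricting to $\Q_p$ and using Theorem \ref{thm-mazur}, we find that $i\equiv0$ or $1\bmod p-1$, and that $U_p$ acts as $1$. By the Eichler--Shimura relation, $T_\ell$ acts as $\ell^i+\ell^{1-i}=1+\ell$. This is impossible, since the index in Theorem \ref{thm-mazur} is prime to $p$.

Thus $A=J(K_k)_{\rm tors}$ has order prime to $p$. The $p$-group $\Gamma=\Gal(K_k/K_{40})$ consists of inertia elements at $p$, and $J$ is semistable. So $\Gamma$ acts unipotently on $A$, and hence trivially. By Proposition \ref{prop-nonvan} and Theorem \ref{thm-kato}(2), $\Gamma$ also acts trivially on $J(K_k)\otimes\Q$. For $x\in X_0(p)(K_k)$, the map $\sigma\mapsto[\sigma x-x]$ is therefore a homomorphism from $\Gamma$ to $A$, and it must be zero. Since $X_0(p)$ has positive genus, $\sigma x=x$.
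\end{proof}

In the multiplicative case we need a family of twists that vanishes in no layer. The usual congruences between modular symbols (see \cite{mtt}) provide one.

\begin{lemma}\label{lem-branch}
Let $f$ be a newform. There is an $i$ such that $L(f,\omega^i\chi_w,1)\neq0$ for every character $\chi_w$ of $p$-power order and $p$-power conductor, including the trivial one.
\end{lemma}
\begin{proof}
For $p\nmid a$ and $k\geq1$, the modular symbol $\{a/p^k,\infty\}$ lies in $H_1(X_0(p),\Z)$. By \cite{manin}, the symbols with $k=1$ generate this group, and $\{a/p,\infty\}=-\{a'/p,\infty\}$ when $aa'\equiv-1\bmod p$. Choose a Hecke eigenfunctional $\varphi\colon H_1(X_0(p),\Z)\to\Qb$ belonging to $f$. Scale it so that its values are integral in $\Qb_p$ and one of them is a unit. Then
$$\lambda=\sum_{a\bmod p}\omega^i(a)\,\varphi(\{a/p,\infty\})$$
is a unit for some $i$. By the relation above, $i\not\equiv0\bmod p-1$.

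Let $p^k$ be the conductor of $\chi=\omega^i\chi_w$. Since $\chi_w\equiv1$ modulo the maximal ideal, the definition of $U_p$ gives
$$\sum_{a\bmod p^k}\chi(a)\,\varphi(\{a/p^k,\infty\})\equiv a_p^{k-1}\lambda\not\equiv0.$$
By Birch's formula, the left side would vanish if $L(f,\chi,1)$ did.
\end{proof}

The next argument is a variant of the formal immersion method of Mazur \cite{mazur2}, which Merel \cite{merel} also applies at $\pp$.

\begin{prop}\label{prop-mult}
If $E/K_k$ satisfies $E[p]\subseteq E(K_k)$, then $E$ has potentially good reduction at $\pp$.
\end{prop}
\begin{proof}
Suppose not. Over the completion of $K_k$, the curve $E$ is a quadratic twist of a Tate curve. Since $E[p]$ and $\mu_p$ are rational, the twist is trivial, and the Tate parameter is $t^p$ for some $t$ in the completion with $v(t)>0$. Let $\zeta$ be a primitive $p$-th root of unity. For $b\in\F_p$, let $C_b\subset E[p]$ be generated by $t\zeta^b$, and put
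$$x_b=(E/C_b,\,E[p]/C_b)\in X_0(p)(K_k).$$
This point lies in the residue disc of the cusp $\infty$, with parameter $q=t\zeta^b$.

Take $f$ and $i$ as in Lemma \ref{lem-branch}, and let $\log_f\colon J(\Qb_p)\to\Qb_p$ be the logarithm attached to $f\,dq/q$. On the disc at $\infty$ we have $\log_f[x-\infty]=\sum a_nq^n/n$. By Theorem \ref{thm-kato}(2), the operator $\sum_{\sigma\in\Delta}\omega^i(\sigma)\sigma$ kills the $f$-part of $J(K_k)\otimes\Qb$. Hence, for every $b$,
$$\sum_{\sigma\in\Delta}\omega^i(\sigma)\sum_{n\geq1}\frac{a_n}{n}\,\sigma(t)^n\,\zeta^{nb\,\omega(\sigma)}=0.$$
Multiply by $\zeta^{-b}/p$ and sum over $b$. Only the terms with $n\,\omega(\sigma)\equiv1\bmod p$ survive. One of them, with $n=1$ and $\sigma=1$, is $t$. All the others have $n\geq2$ and $p\nmid n$, so their valuation is at least $2v(t)$. This contradicts $t\neq0$.
\end{proof}

\section{Proof of the main theorem}\label{sec-main}

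Let $E/K_\infty$ satisfy $E[p]\subseteq E(K_\infty)$, and suppose that $E$ is not potentially supersingular. Choose $k\geq41$ such that $E$ and its $p$-torsion are defined over $K_k$. By Proposition \ref{prop-mult}, $E$ is potentially ordinary. We will find a regular $i$ and a polynomial $m$ such that $y_m^{(i)}$ is not a $p$-th power in $L_k$, contradicting Proposition \ref{prop-global}.

Let $\Eb/\Fb_p$ be the reduction of $E$ over an extension of $L_k$ where it is good. Inertia acts on $\Eb$ through $\Aut(\Eb)$, and it fixes a point of order $p$. A non-trivial automorphism has at most four fixed points. So the action is trivial, and $E$ has good reduction over $L_k$.

Choose $P\in E[p]$ with non-zero reduction $\Pb$. Let $q$ and $u$ be the parameters of $(E,P)$ given by Theorem \ref{thm-ST}, so that $u\in L_k$ and $u^p=q$. Let $Q\in E[p]$ correspond to a primitive $p$-th root of unity $\zeta\in\widehat{\mathbb G}_m$.

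\begin{lemma}\label{lem-u}
We have $u\in L_{41}$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm-x0}, $j(E)\in K_{40}$. If $\sigma\in\Gal(L_k/L_{40})$, then $E^\sigma$ is a deformation of $\Eb$ with parameter $\sigma(q)$ and with the same $j$-invariant as $E$. Hence $\sigma(q)$ lies in the orbit of $q$ under $\Aut(\Eb)$, which has at most $6$ elements. Since $\Gal(L_k/L_{40})$ is a $p$-group, $q\in L_{40}$. So $L_{40}(u)$ is a subextension of degree at most $p$ of the cyclic extension $L_k/L_{40}$.
\end{proof}

Let $\AH(Y)=\exp\bigl(\sum_{n\geq0} Y^{p^n}/p^n\bigr)\in\Z_p[[Y]]$ be the Artin--Hasse series, and define $\varpi$ by $\AH(\varpi)=\zeta$. Then $v(\varpi)=1/(p-1)$, and $\AH(\omega(b)\varpi)=\zeta^b$ for $b\in\F_p^\times$. In what follows, $e(r,s)$ refers to the pair $(\Eb,\Pb)$.

\begin{prop}\label{prop-local}
Let $4\leq r\leq p-3$ and $0\leq s\leq r-4$, and put $m(aP+bQ)=a^sb^{\,p-1-r}$, where $0^0=1$. There is a power series $F\in W[\zeta][[z]]$ such that
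$$y_m=1+\varpi^rF(u-1)\quad\text{in } L_k^\times/L_k^{\times p},$$
and which has the following properties.
\begin{enumerate}
\item If $s\geq1$ and $e(r,s)\neq0$, then $F(0)$ is a unit.
\item If $e(r+1,s+1)\neq0$, then $F'(0)$ is a unit.
\end{enumerate}
\end{prop}
\begin{proof}
Over $W[[z]]$, consider the deformation of $\Eb$ with parameter $(1+z)^p$, together with the point $P_z$ corresponding to $1+z$. It specializes to $(E,P)$ at $z=u-1$. Let $D=Z\,d/dZ$ be the derivation coming from $\widehat{\mathbb G}_m$. For $a\neq0$, put
$$G_a(Y)=\theta\bigl(aP_z+\AH(Y)\bigr)/\theta(aP_z)\ \in\ 1+YW[[z,Y]],$$
where $+$ is addition on the curve. For $a=0$, write $\theta(\AH(Y))=\kappa Y^{c^2-1}G_0(Y)$ with $G_0(0)=1$ and $\kappa$ a unit. The coefficients of $G_0$ are power series in $(1+z)^p-1$. Now define
$$\Pi(Y)=\prod_{a\in\F_p}\ \prod_{b\in\F_p^\times}G_a(\omega(b)Y)^{\omega(a)^s\omega(b)^{-r}}\ \in\ 1+YW[[z,Y]].$$
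Since $\sum_bb^{\,p-1-r}\equiv0\bmod p$, and each $\omega(b)$ is a $p$-th power, the factors omitted from $G_a$ contribute only a $p$-th power to $y_m$. So $y_m$ is the class of $\Pi(\varpi)$ at $z=u-1$.

Modulo $Y^{r+1}$ we may take logarithms, and $\AH(Y)\equiv\exp Y$. The sum $\sum_b\omega(b)^{n-r}$ is $0$ for $1\leq n<r$, and is $p-1$ for $n=r$. Therefore
$$\Pi(Y)\equiv1+\frac{p-1}{r!}\Bigl(\sum_{a\neq0}\omega(a)^s(D^r\log\theta)(aP_z)+\Psi\Bigr)Y^r\ \bmod Y^{r+1}.$$
Here $\Psi$ comes from $a=0$. It is zero if $s\geq1$, and it is always a power series in $(1+z)^p-1$, so $\Psi'(0)\equiv0\bmod p$. Define $F$ by $\Pi(\varpi)=1+\varpi^rF$. If $s\geq1$, then \eqref{eq-dlog} gives
$$F(0)\equiv-\frac{c^{r-s}-c^2}{r!}\,e(r,s)\bmod\varpi.$$
Modulo $(p,z^2)$ we have $(1+z)^p=1$. So the deformation of the curve is trivial, and $aP_z$ is the translate of $a\Pb$ by $1\pm az\in\widehat{\mathbb G}_m$. Differentiating in $z$ thus replaces $(D^r\log\theta)(a\Pb)$ by $\pm a\,(D^{r+1}\log\theta)(a\Pb)$. It follows that
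$$F'(0)\equiv\mp\frac{c^{r-s}-c^2}{r!}\,e(r+1,s+1)\bmod\varpi.$$
Finally, $c^{r-s}\not\equiv c^2\bmod p$, since $4\leq r-s\leq p-3$ and $c$ is a primitive root.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
We first separate the contributions of the different layers to $u$. Put $z_{41}=u-1$. For $j=41,\dots,2$ in turn, let $z_{j-1}\in L_{j-1}$ be an element closest to $z_j$, and put $\delta_j=z_j-z_{j-1}$. All the $z_j$ have positive valuation. If $\delta_j\neq0$, then the integer $\alpha_j=e_jv(\delta_j)$ is prime to $p$. Indeed, $L_j$ and $L_{j-1}$ have the same residue field, so otherwise $z_{j-1}$ could be improved. Put $\delta_1=1$ and $\alpha_1=0$, and let $\mathcal J=\{j:\delta_j\neq0\}$.

For $r,s$ and $F$ as in Proposition \ref{prop-local}, we have $y_m=\prod_{j\in\mathcal J}y_j$, where
$$y_1=1+\varpi^rF(z_1),\qquad y_j=\frac{1+\varpi^rF(z_j)}{1+\varpi^rF(z_{j-1})}\quad(j\geq2).$$
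Each $y_j$ lies in $L_j$, and
\begin{equation}\label{eq-val}
e_jv(y_j-1)\geq n_j(r):=rp^{j-1}+\alpha_j.
\end{equation}
Equality holds for $j=1$ if $F(0)$ is a unit, and for $j\geq2$ if $F'(0)$ is a unit. Note that $n_j(r)$ is prime to $p$, and that $n_j(r)\equiv r+\alpha_j\bmod p-1$.

Consider the functions $N_j(r)=p^j-n_j(r)$, for $j\in\mathcal J$, on the integers of $[5p/6,p-3]$. There are at most $41$ of them, and they are linear with distinct slopes. So there are an index $j_0$ and a run of at least $p/300$ consecutive values of $r$ on which $N_{j_0}(r)>N_j(r)$ for all $j\neq j_0$. On this run, $N_{j_0}(r)\geq N_1(r)=p-r>0$.

Put $r^*=r$ if $j_0=1$, and $r^*=r+1$ otherwise. By Proposition \ref{prop-rows}, there is a sub-run of length at least $p/600-1$ on which $r^*$ is good. By Lemma \ref{lem-bern}, this sub-run contains an $r$ for which
$$i=r+\alpha_{j_0}$$
is regular. Fix this $r$. Since $r^*$ is good, we can choose $s$ with $0\leq s\leq r-4$ so that part (1) of Proposition \ref{prop-local} applies if $j_0=1$, and part (2) applies if $j_0\geq2$. Then \eqref{eq-val} is an equality for $j=j_0$.

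Lemma \ref{lem-break} now gives
$$\br\bigl(y_{j_0}^{(i)}\bigr)=N_{j_0}(r),\qquad \br\bigl(y_j^{(i)}\bigr)\leq\max(N_j(r),0)<N_{j_0}(r)\quad(j\neq j_0).$$
Hence $\br(y_m^{(i)})=N_{j_0}(r)>0$, and $y_m^{(i)}$ is not a $p$-th power in $L_k$. On the other hand, $m(0)=0$ and $m$ has degree $s+p-1-r\leq p-5$. So $y_m^{(i)}=1$ by Proposition \ref{prop-global}. This contradiction proves the theorem.
\end{proof}

\section{Torsion over the cyclotomic tower}\label{sec-cons}

\begin{proof}[Proof of Corollary \ref{cor-merel}]
By Theorem \ref{thm-main}, such a curve would be potentially supersingular. It acquires good reduction over an extension of $L_1$ of degree at most $6$. There, its $p^2-1$ points of order $p$ lie in the formal group, and each of their parameters has valuation at least $1/(6(p-1))$. These valuations add up to $v(p)=1$, so $p+1\leq6$, a contradiction.
\end{proof}

\begin{lemma}\label{lem-isog}
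If $\#E(K_\infty)[p^\infty]\geq p^{2n}$, then $E$ is $K_\infty$-isogenous to a curve $E'$ with $E'[p^n]\subseteq E'(K_\infty)$.
\end{lemma}
\begin{proof}
Choose a basis $x_1,x_2$ of $T=T_pE$ and integers $a\leq b$ with $a+b\geq2n$, such that $x_1/p^a$ and $x_2/p^b$ give rational points. We may assume that $a<n$, so that $b>n$. For $g\in\Gal(\Qb/K_\infty)$, we have $(g-1)x_2\in p^bT$ and $(g-1)x_1=\lambda x_1+\mu x_2$ with $\mu\in p^a\Z_p$. Since $\det g=1$, we get $\lambda\in p^b\Z_p$. So the lattice $T'$ spanned by $x_1$ and $x_2/p^{n-a}$ satisfies $(g-1)T'\subseteq p^nT'$. It is the Tate module of the required curve.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-primary}]
The potential reduction type is invariant under isogeny. So (1) follows from Theorem \ref{thm-main} and Lemma \ref{lem-isog} with $n=1$.

For (2), suppose that $E$ is potentially supersingular and that $\#E(K_\infty)[p^\infty]\geq p^{82}$. By Lemma \ref{lem-isog}, we may assume that $E[p^{41}]\subseteq E(K_\infty)$. Applying Theorem \ref{thm-lubin} repeatedly, we find a chain of $41$ isogenies of degree $p$ from $E$ to a curve $E'$ with
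$$0<h(E')\leq\frac{1}{p^{40}(p+1)}.$$
Each partial composite has kernel inside $E[p^{41}]$, so the chain is defined over $K_\infty$. Thus $E'$ has a $p$-isogeny over $K_\infty$, and $j(E')\in K_{40}$ by Theorem \ref{thm-x0}.

Let $\widetilde\jmath\in W$ lift the reduction of $j(E')$. In characteristic $p$, the Hasse invariant is a parameter on the deformation space of a supersingular curve, and this space maps to the $j$-line with ramification index $e\leq3$. Hence $v(j(E')-\widetilde\jmath)=e\,h(E')$. Since $j(E')-\widetilde\jmath\in L_{40}$, we obtain
$$\frac{1}{(p-1)p^{39}}\leq\frac{3}{p^{40}(p+1)},$$
which is false.
\end{proof}

\end{document}
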